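\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathpazo,euscript,fullpage,microtype}

\def\C{\EuScript{C}}
\def\K{\EuScript{K}}
\def\U{\EuScript{U}}
\def\EE{\mathsf{E}}
\def\eps{\varepsilon}
\def\reals{\mathbb{R}}
\def\bd{\partial}
\def\etal{\textsl{et~al.}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}

\title{Union of Random Minkowski Sums in Any Dimension\\
and the Free Space of a Convex Robot}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $C_1,\ldots,C_n$ be pairwise-disjoint closed sets in $\reals^d$, $d\ge2$,
and let $B$ be a convex body containing the origin, all of constant description
complexity. We prove that the union of the Minkowski sums $C_i\oplus r_iB$ has
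expected complexity $O(n^{d-1+\eps})$, for any $\eps>0$, when
$r_1,\ldots,r_n$ is a random permutation of an arbitrary list of radii. The
exponent $d-1$ is optimal for every list of positive radii, whereas an
adversarial assignment can produce $\Omega(n^d)$ vertices. Near-optimal bounds
were known in the plane and, for particular shapes, in three dimensions. In
higher dimensions the result is new even for equal radii and a Euclidean ball.

For equal radii, $B$ may also vary with additional parameters. It follows that
the \emph{entire} free space of a convex robot with $D$ degrees of freedom,
among which are all translations, has complexity $O(n^{D-1+\eps})$ amid $n$
disjoint obstacles. For rigid motions in $\reals^3$ this is $O(n^{5+\eps})$.
Finally, if the sets $C_i$ have dimension at most $d-2$, the bound
$O(n^{d-1+\eps})$ holds for all radii, with neither randomness nor
disjointness.
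\end{abstract}

\section{Introduction}
\label{sec:intro}

\paragraph{Union of random Minkowski sums.}
Fix $d\ge2$. Let $\C=\{C_1,\ldots,C_n\}$ be a family of closed subsets of
$\reals^d$, called \emph{sites}, and let $B\subset\reals^d$ be a compact convex
set that contains the origin. All these sets have \emph{constant (description)
complexity}: each is a Boolean combination of a bounded number of polynomial
inequalities of bounded degree. The sites need not be convex. Given
\emph{radii} $r_1,\ldots,r_n\ge0$, put
\[
K_i=C_i\oplus r_iB,\qquad \K=\{K_1,\ldots,K_n\},\qquad
\U=K_1\cup\cdots\cup K_n .
\]
A \emph{vertex} of the arrangement of $\K$ is an isolated point of the
intersection of the boundaries of $d$ members of $\K$. Its \emph{depth} is the
number of other members that contain it. The vertices of $\U$ are those of
depth $0$, and their number is the \emph{complexity} of $\U$. In general
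position this count governs the number of faces of all dimensions on $\bd\U$,
up to an additive $O(n^{d-1})$; see~\cite{APS,SA}. With vertices defined in
this way, we will not need a general position assumption.

The complexity of $\U$ is always $O(n^d)$, and it can be $\Omega(n^d)$ even
for pairwise-disjoint convex sites. Agarwal, Har-Peled, Kaplan, and
Sharir~\cite{AHKS} discovered that in the plane this behavior disappears when
the radii are assigned at random: for disjoint convex sites and a disk $B$,
the expected complexity is near-linear. We show that a factor of almost $n$ is
saved in every dimension and for every $B$.

\paragraph{Motion planning.}
The case of equal radii is a special case of the random one, and it is a
classical problem in its own right. When all $r_i=1$, the complement of $\U$
is the \emph{free space} of the robot $-B$ translating amid the obstacles
$C_i$. More generally, a robot with $D$ degrees of freedom has a free space of
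complexity $O(n^D)$. A single connected component of it has complexity
$O(n^{D-1+\eps})$~\cite{Ba}, but for a non-convex robot all the components
together can have complexity $\Omega(n^D)$. For a convex robot, the known cases
suggest that the single-component bound should hold for the entire free space.
We prove that it does, provided that the robot is free to translate.

\paragraph{Related work.}
\textbf{(i) \textit{Prescribed radii.}}
Kedem \etal~\cite{KLPS} proved that, for disjoint convex sites in the plane
and equal radii, the complexity of $\U$ is linear. In $\reals^3$,
near-quadratic bounds for equal radii and disjoint polyhedral sites are due to
Aronov and Sharir~\cite{ArS} when $B$ is a polytope, and to Agarwal and
Sharir~\cite{AS} when $B$ is a ball. Ezra~\cite{Ez} obtained a near-quadratic
bound for cylinders of arbitrary radii in $\reals^3$. Related bounds are known
for fat tetrahedra~\cite{ES} and for round objects in three and four
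dimensions~\cite{AEKS}; see the survey~\cite{APS}. To our knowledge, the
literature has no bound below $O(n^d)$ for general $B$ and $d\ge3$, nor for a
ball $B$ and general sites when $d\ge4$. Some restriction on $B$ is necessary,
since $n$ translates of a convex body of unbounded complexity in $\reals^3$
can enclose $\Omega(n^3)$ holes~\cite{ACDG}.

When rotations are allowed, the free space has near-quadratic complexity for a
convex polygon in the plane~\cite{LS}, and complexity $O(n^{4+\eps})$ for a
segment in $\reals^3$~\cite{Ko}. For a general convex body in $\reals^3$, with
six degrees of freedom, we know of no previous bound better than $O(n^6)$.

\smallskip\noindent
\textbf{(ii) \textit{Random radii.}}
The planar bounds in~\cite{AHKS} are $O(n^{1+\eps})$ for convex sites and
$O(n\log n)$ for polygons of constant size. Har-Peled and Raichel~\cite{HR}
improved the former to $O(n\,\mathrm{polylog}\,n)$ through their analysis of
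randomly weighted Voronoi diagrams. Agarwal, Kaplan, and Sharir~\cite{AKS}
proved an expected bound of $O(n^{2+\eps})$ for disjoint triangles and a
polytope $B$ in $\reals^3$. They also treated axis-parallel cubes in higher
dimensions.

The argument of~\cite{AHKS} for convex sites has two ingredients: a bound for
equal radii, and a small decomposition of the complement of a union into cells
of constant complexity. Such a decomposition was recently obtained in
$\reals^3$~\cite{AES}. For $d\ge4$ neither ingredient was available. We supply
the first and avoid the second.

\paragraph{Our models.}
We use the two models of~\cite{AHKS}. In the \emph{permutation model} we are
given a multi-set $\Theta$ of $n$ non-negative numbers, and they are assigned
to the sites by a uniformly random bijection. In the \emph{density model} the
radii are independent samples from one arbitrary distribution. As observed
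in~\cite{AHKS}, conditioning on the multi-set of samples turns the second
model into the first, so we state our results for the permutation model.

\paragraph{Our results.}
In all upper bounds $\eps>0$ is arbitrary. The constants of proportionality
depend only on $\eps$, on the dimension, and on the description complexity. In
particular, they do not depend on the radii or on the shape of $B$.

\begin{theorem}\label{thm:random}
Let $\C$ be a family of $n$ pairwise-disjoint closed sets in $\reals^d$, and
let $B$ be a compact convex set containing the origin, all of constant
complexity. For every $\Theta$, the expected complexity of $\U$ under the
permutation model is $O(n^{d-1+\eps})$.

Conversely, if the origin is interior to $B$, then for every $\Theta$
consisting of positive numbers there are $n$ pairwise-disjoint convex sites
for which the expected complexity is $\Omega(n^{d-1})$.
\end{theorem}

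Most of the work goes into equal radii, where we allow $p\ge0$ further
parameters. Put $D=p+d$ and write points of $\reals^D$ as $z=(y,x)$, with
$y\in\reals^p$ and $x\in\reals^d$. The \emph{fiber} of a set
$S\subseteq\reals^D$ at $y$ is $S_y=\{x\mid(y,x)\in S\}$. Minkowski sums are
taken fiberwise, so that $(C\oplus B)_y=C_y\oplus B_y$. Vertices in
$\reals^D$ are defined by $D$ boundaries.

\begin{theorem}\label{thm:equal}
Let $d\ge2$, $p\ge0$, and $D=p+d$. Let $C_1,\ldots,C_n\subseteq\reals^D$ be
pairwise-disjoint closed sets, and let $B\subset\reals^D$ be a compact set
with convex (possibly empty) fibers, all of constant complexity. Then
$\bigcup_i(C_i\oplus B)$ has complexity $O(n^{D-1+\eps})$.
\end{theorem}

\begin{cor}\label{cor:rigid}
Consider a compact convex robot amid $n$ pairwise-disjoint closed obstacles in
$\reals^d$, all of constant complexity. The entire free space has complexity
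$O(n^{d-1+\eps})$ under translations, and $O(n^{d(d+1)/2-1+\eps})$ under rigid
motions. For rigid motions in $\reals^3$ the bound is $O(n^{5+\eps})$.
\end{cor}

The next theorem shows that randomness is needed only when the sites can
contain pieces of hypersurfaces. It extends the bound of~\cite{Ez} to all
dimensions, to curved sites, and to all $B$.

\begin{theorem}\label{thm:low}
Let $C_1,\ldots,C_n\subset\reals^d$ be closed sets of dimension at most $d-2$,
not necessarily disjoint, and let $B$ be as in Theorem~\ref{thm:random}, all
of constant complexity. For every choice of radii, the complexity of $\U$ is
$O(n^{d-1+\eps})$.
\end{theorem}

As in~\cite{AHKS}, the technique of Clarkson and Shor~\cite{CS} extends the
random bound to shallow vertices.

\begin{cor}\label{cor:level}
In the setting of Theorem~\ref{thm:random}, for $1\le k\le n$, the expected
number of vertices of depth at most $k$ is $O(n^{d-1+\eps}k^{1-\eps})$.
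\end{cor}

The proof has three steps. In Section~\ref{sec:thick} we bound the union of
sets that are \emph{thick}, meaning that a random line through a given point
is unlikely to cut them in a relatively short chord. This already yields
Theorem~\ref{thm:low} (Section~\ref{sec:low}). Minkowski sums with general
sites are not thick, but we show in Section~\ref{sec:equal} that they are
thick near any algebraic hypersurface of bounded degree. We then use
disjointness to cut space by such hypersurfaces and to recurse away from them.
In Section~\ref{sec:random} we reduce random radii to equal radii.

Several ideas come from earlier work. Viewing objects from a well-chosen
direction is a feature of~\cite{AS,AEKS}. Cutting a cell along the disjoint
objects that span it is the ``free cut'' of Paterson and Yao~\cite{PY}. The
proof of Lemma~\ref{lem:rivals} adapts the standard model-theoretic argument
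that bounds alternation along indiscernible sequences; see~\cite{Si}. Treating
the sites of larger radius as a random sample is the starting point of
both~\cite{AHKS} and~\cite{HR}. Our recursions use Guth's polynomial
partitioning~\cite{Gu}.

\section{The Case of Thick Sets}
\label{sec:thick}

\subsection{Tools and terminology}

We use the following standard facts freely; see~\cite{BPR,vdD}. A set defined
from sets of constant complexity by a first-order formula of bounded length has
constant complexity, whatever the values of the real parameters in the formula.
A set of constant complexity has $O(1)$ connected components. If it lies in
$\reals^e$ and has dimension less than $e$, it is contained in the zero set
$Z(Q)$ of a nonzero polynomial $Q$ of bounded degree. The points of $\reals^e$
realize $O(h^e)$ membership patterns in any $h$ sets of constant complexity.

We also need three more specific tools. Their constants depend only on $e$ and
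on the complexity or degree of the given objects.

\begin{itemize}
\item[(T1)] \emph{Cylindrical decomposition}~\cite{BPR}. Given $O(1)$ sets of
constant complexity in $\reals^e\times\reals$, there is a nonzero polynomial
$Q$ of bounded degree on $\reals^e$ with the following property. Over every
connected open set $\sigma$ disjoint from $Z(Q)$ there are $O(1)$ continuous
functions $f_1<f_2<\cdots$ such that each given set meets
$\sigma\times\reals$ in a union of some of their graphs and some of the open
bands into which these graphs cut $\sigma\times\reals$.

Consequently, if $S$ is one of the given sets, a component of
$S\cap(\sigma\times\reals)$ is a maximal run of consecutive graphs and bands
in $S$. It meets each vertical line over $\sigma$ in one interval, and it
contains the graph of a continuous function on $\sigma$.

\item[(T2)] \emph{Polynomial partitioning}~\cite{Gu}. Given $n$ nonzero
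polynomials $Q_i$ of bounded degree on $\reals^e$ and an integer $\Delta\ge1$,
there is a nonzero polynomial $P$ of degree at most $\Delta$ such that each
\emph{cell}, that is, each component of $\reals^e\setminus Z(P)$, meets
$O(n/\Delta)$ of the sets $Z(Q_i)$. There are $O(\Delta^e)$ cells. For any
nonzero $Q$ of bounded degree, $Z(Q)\setminus Z(P)$ has $O(\Delta^{e-1})$
components~\cite{BB,ST}.

\item[(T3)] \emph{Volumes of tubes}~\cite{Wo}. Let $Q$ be a nonzero polynomial
of bounded degree on $\reals^e$. In any ball of radius $\rho$, the points
within distance $\delta$ of $Z(Q)$ have volume $O(\delta\rho^{e-1})$.
\end{itemize}

\paragraph{Traces.}
Let $\K$ be an indexed family of subsets of $\reals^D$. A \emph{trace} of $\K$
is a subfamily $T$ of exactly $D$ members for which some point, a
\emph{witness}, lies in all members of $T$ and in no other member of $\K$. The
trace is \emph{robust in} $\Omega\subseteq\reals^D$ if its witnesses in
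$\Omega$ form a set of positive volume, and it is \emph{robust} if this holds
for $\Omega=\reals^D$. Each of these properties persists in every subfamily of
$\K$ that contains $T$.

If the sets are closed, every vertex of their union witnesses a trace, and each
trace accounts for $O(1)$ vertices. All our upper bounds will therefore be
proved for traces.

\paragraph{Chords and thickness.}
Let $D=p+d$ with $d\ge2$, and call the last coordinate of a point its
\emph{height}. For $z\in\reals^D$ and a \emph{slope} $w\in\reals^{d-1}$, put
\[
\ell(z,w)=\{z+t\,(0,w,1)\mid t\in\reals\},\qquad 0\in\reals^p .
\]
This line stays in the fiber of $z$. Its \emph{intercept} is its point at
height $0$, regarded as a point of $\reals^{D-1}$. Lengths and distances along
such a line are measured by differences of height. A \emph{chord} of a set $K$
on a line $\ell$ is a connected component of $\ell\cap K$. Random slopes are
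drawn uniformly from $W=[0,1]^{d-1}$.

Fix $\Omega\subseteq\reals^D$ and $c>0$. For $z\in\Omega$, let $J(z,w)$ be the
chord of $\Omega$ on $\ell(z,w)$ that contains $z$. The slope $w$ is
\emph{bad} for $(z,K)$ if $K$ has a chord $I$ on $\ell(z,w)$ with
\[
I\subseteq J(z,w)\qquad\text{and}\qquad |I|<c\cdot\dist(z,I).
\]
We say that $K$ is \emph{$c$-thick in $\Omega$} if, for every $z\in\Omega$, a
random slope is bad for $(z,K)$ with probability at most $1/(4D)$.

\begin{prop}\label{prop:thick}
Let $\Omega$ and the $n$ members of $\K$ be sets of constant complexity in
$\reals^D$, and suppose that each member is $c$-thick in $\Omega$. Then $\K$
has $O(n^{D-1+\eps})$ traces that are robust in $\Omega$. The constant of
proportionality depends also on $c$.
\end{prop}

\subsection{Proof of Proposition~\ref{prop:thick}}

We will compare each set with only $2D$ other sets, chosen so that on every
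line almost all sets lose the comparison. This reduces the problem to
partitioning the $(D-1)$-dimensional space of intercepts.

Let $A=(A_{-D},\ldots,A_0,\ldots,A_D)$ be a sequence of $2D+1$ distinct members
of $\K$, which we call a \emph{window}. A line $\ell$ of slope $w$
\emph{accepts} $A$ if there is a point $z\in\ell\cap\Omega\cap A_0$ such that
\begin{itemize}
\item[(i)] $z$ lies in at most $D$ members of $A$, and
\item[(ii)] $w$ is bad neither for $(z,A_{-1})$ nor for $(z,A_1)$.
\end{itemize}
Otherwise $\ell$ \emph{rejects} $A$. The lines that accept $A$ form a set of
constant complexity in the space of slopes and intercepts.

\begin{lemma}\label{lem:reject}
There is a constant $\Lambda$ such that, for every line $\ell$, every sequence
of $\Lambda$ distinct members of $\K$ has a subsequence of length $2D+1$ that
$\ell$ rejects.
\end{lemma}

\begin{proof}
Identify $\ell$ with $\reals$ by height. For an interval $I$, write
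$I^\uparrow=I+[0,\infty)$ and $I^\downarrow=I+(-\infty,0]$. Sets of either kind
are totally ordered by inclusion. Put $g=\lceil1/c\rceil+2$ and $m=(2D+2)g$.

Each member of $\K$ has $O(1)$ chords on $\ell$, and so does $\Omega$. By the
pigeonhole principle and Ramsey's theorem, if $\Lambda$ is large enough we can
pass to a subsequence of length $m$ whose members all have the same number of
chords, and such that, for every $s$, their $s$-th lowest chords
$I_1,\ldots,I_m$ satisfy the following conditions.
\begin{itemize}
\item[(a)] They all meet the same chords of $\Omega$.
\item[(b)] Either every two of them intersect, or no two do.
\item[(c)] Each of the sequences $(I_j^\uparrow)$, $(I_j^\downarrow)$, and
$(|I_j|)$ is weakly monotone.
\end{itemize}
Let $A$ consist of the members in positions $g,2g,\ldots,(2D+1)g$, and let
$a=(D+1)g$ be the position of $A_0$. Take any $z\in\ell\cap\Omega\cap A_0$. It
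lies in the $s$-th chord of $A_0$ for some $s$; let $I_1,\ldots,I_m$ refer to
this $s$. We show that $z$ violates (i) or (ii).

Suppose first that every two of these chords intersect. They then have a common
point $o$. Assume that $z\ge o$, the other case being symmetric. By (c), for
all $j$ on one side of $a$ we have
$I_j^\downarrow\supseteq I_a^\downarrow\ni z$. Since $o\in I_j$, this gives
$z\in I_j$. Thus $z$ lies in $A_0$ and in $D$ further members of $A$, and (i)
fails.

Suppose next that the chords are pairwise disjoint. By (c) they occur along
$\ell$ in the order of their indices or in the reverse order. By (a) they all
meet $J=J(z,w)$, so $I_2,\ldots,I_{m-1}$ are contained in $J$. Assume that the
lengths are non-increasing. Between $I_a$ and $I_{a+g}$ there are $g-1>1/c$
chords, each at least as long as $I_{a+g}$. Hence $\dist(z,I_{a+g})$ is
positive and is at least $(g-1)|I_{a+g}|$, so that
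$|I_{a+g}|<c\cdot\dist(z,I_{a+g})$. Thus $w$ is bad for $(z,A_1)$. If the
lengths are non-decreasing, the same argument shows that $w$ is bad for
$(z,A_{-1})$. In either case (ii) fails.
\end{proof}

\begin{lemma}\label{lem:rivals}
For every $\eta>0$ there is a constant $n_0$ with the following property. Apart
from at most $n_0+\eta n$ \emph{exceptional} members, every $K\in\K$ can be
assigned a window $A(K)$ whose middle member is $K$, in such a way that each
line accepts $A(K)$ for at most $\eta n$ members $K$.
\end{lemma}

\begin{proof}
For any $h$ windows, the lines realize $O(h^{D+d-2})$ patterns of acceptance
and rejection. Fix a constant $h$ for which this number is less than $2^h$.
Take $\Lambda\ge2D+1$ as in Lemma~\ref{lem:reject}, and fix an integer
$k\ge h(2\Lambda+1)/\min\{\eta,1\}$.

Order $\K$ arbitrarily. An increasing sequence of $h(2D+1)$ members splits into
$h$ consecutive windows. Color the sequence by the set of patterns that the
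lines realize on these windows. There are boundedly many colors, and no color
contains all $2^h$ patterns. By Ramsey's theorem, there is a constant $n_0$
such that any $n_0$ members contain $k$ members all of whose increasing
$h(2D+1)$-tuples have the same color. Call such a $k$-term subsequence a
\emph{stack}. Remove stacks from $\K$ one at a time until fewer than $n_0$
members remain.

The remaining members are exceptional, and so are the first $\Lambda$ and the
last $\Lambda$ members of each stack. This makes at most
$n_0+2\Lambda n/k\le n_0+\eta n$ exceptional members. For any other $K$, let
$A(K)$ consist of $K$, its $D$ predecessors, and its $D$ successors in its
stack.

Fix a line $\ell$ and a stack. Call an interval of the stack \emph{mixed} if it
contains an increasing window that $\ell$ accepts and another that $\ell$
rejects. There cannot be $h$ disjoint mixed intervals. Otherwise, by picking a
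suitable window from each of them, we could make $\ell$ realize any prescribed
pattern, and the common color of the stack would contain all $2^h$ patterns.

If $\ell$ accepts $A(K)$, then by Lemma~\ref{lem:reject} the interval of
$2\Lambda+1$ members centered at $K$ is mixed. Hence this happens for at most
$h(2\Lambda+1)\le\eta k$ members of the stack. Summing over the stacks proves
the lemma.
\end{proof}

\paragraph{Putting it all together.}
Let $F(m)$ be the maximum number of traces robust in $\Omega$, over all
subfamilies of at most $m$ members. Let $\Delta$ be a large constant. Take a
subfamily of size $m$ with $N$ such traces, and apply Lemma~\ref{lem:rivals} to
it with $\eta=1/\Delta$.

For each of these traces $T$, choose a ball $X_T\subseteq\Omega$ of witnesses.
One exists because a semi-algebraic set of positive volume has an interior
point. Call $z\in X_T$ \emph{good for $w$} if $\ell(z,w)$ accepts $A(K)$ for
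every non-exceptional $K\in T$. The point $z$ lies in exactly $D$ members of
the subfamily, so it satisfies (i) for each of these windows. By thickness, the
at most $2D$ conditions in (ii) hold simultaneously with probability at least
$1/2$. Let $\varphi_T(w)\in[0,1]$ be the fraction of $X_T$ that is good for
$w$. Fubini's theorem gives $\int_W\varphi_T\ge1/2$. We can therefore fix a
slope $w$ with $\sum_T\varphi_T(w)\ge N/2$. At least $N/2$ traces then have
$\varphi_T(w)>0$.

For a non-exceptional $K$, let $S_K\subseteq\reals^{D-1}$ be the set of
intercepts of the lines of slope $w$ that accept $A(K)$. Its complexity is
bounded \emph{independently of $\Delta$}, because a window has only $2D+1$
members. Choose a nonzero polynomial $Q_K$ of bounded degree that vanishes on
$\bd S_K$, and apply (T2) to these polynomials to obtain $P$.

For a cell $\tau$, let $\K_\tau$ consist of the exceptional members and of
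those $K$ for which $S_K$ meets $\tau$. In the latter case either $Z(Q_K)$
meets $\tau$, or $\tau\subseteq S_K$. The first alternative occurs for
$O(m/\Delta)$ members by (T2), and the second for at most $m/\Delta$ members by
Lemma~\ref{lem:rivals}. Thus $|\K_\tau|=O(m/\Delta)$ whenever
$m\ge\Delta n_0$.

The points $z$ for which the intercept of $\ell(z,w)$ lies on $Z(P)$ have
volume zero. So a trace $T$ with $\varphi_T(w)>0$ has a good witness whose
intercept lies in some cell $\tau$. Then $T\subseteq\K_\tau$, and $T$ is a
trace of $\K_\tau$ that is robust in $\Omega$. We conclude that
\[
F(m)\le a_1\Delta^{D-1}F(a_2m/\Delta)\qquad\text{for }m\ge\Delta n_0,
\]
where $a_1$ and $a_2$ do not depend on $\Delta$. Choose $\Delta>2a_2$ so that
$a_1a_2^{D-1+\eps}\le\Delta^\eps$, and use $F(m)\le m^D$ for $m<\Delta n_0$.
Induction yields $F(m)=O(m^{D-1+\eps})$. \hfill$\Box$

\subsection{Chords of a union of translates}

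We now work in a single fiber $\reals^d$. Call a compact convex set
\emph{normalized} if it contains a ball of radius $1$ and is contained in the
concentric ball of radius $d$. By John's theorem, every compact convex set with
nonempty interior has a normalized linear image.

We will use the following estimate. Let $w\in W$, $t\ne0$, and let
$u=(u',u_d)\in\reals^{d-1}\times\reals$ satisfy $\|u\|\le|t|/2$. The line
through the origin and the point $t(w,1)+u$ has a slope $w'$ with
\begin{equation}\label{eq:slope}
\|w'-w\|=\frac{\|u'-u_dw\|}{|t+u_d|}\le\frac{2\sqrt d\,\|u\|}{|t|}.
\end{equation}

\begin{lemma}\label{lem:near}
Let $K\subseteq\reals^d$ be a set of constant complexity that is a union of
translates of $rB$, where $B$ is normalized and $r>0$. For all $\eta>0$ and
$R\ge1$ there is $c>0$, depending only on $\eta$, $R$, $d$, and the complexity
of $K$, such that for every $z\in\reals^d$ the following event has probability
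at most $\eta$: $K$ has a chord $I$ on $\ell(z,w)$ with
\[
\dist(z,I)\le Rr\qquad\text{and}\qquad|I|<c\cdot\dist(z,I).
\]
\end{lemma}

\begin{proof}
We may assume that $r=1$ and that $z$ is the origin. Such a chord lies entirely
at positive or entirely at negative heights. By symmetry it suffices to bound
the probability of the first case by $\eta/2$. Let $0<\gamma\le1$ be a
parameter, and put $c=\gamma/(16d^3R)$. For any slope $w\in\reals^{d-1}$, call
a chord $I$ of $K$ on $\ell(0,w)$ \emph{thin} if $0<\inf I\le R$ and
$|I|<c\inf I$.

The map $\Psi(w,t)=t(w,1)$ is a homeomorphism from
$\reals^{d-1}\times(0,\infty)$ onto the open upper halfspace. Apply (T1) to the
preimage of $K$ and to the preimage of the union of all thin chords. The degree
of the resulting polynomial $Q$ is bounded independently of $\gamma$ and $R$.
We claim that every $w_0\in W$ with a thin chord lies within distance $\gamma$
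of $Z(Q)$. By (T3) these slopes then have measure $O(\gamma)$, and a small
enough $\gamma$ proves the lemma.

Suppose, to the contrary, that the ball $\beta$ of radius $\gamma$ about $w_0$
misses $Z(Q)$. Let $x_0=\Psi(w_0,t_0)$ be a point of a thin chord, so that
$t_0\le2R$. Let $G$ be the component of $\Psi^{-1}(K)\cap(\beta\times\reals)$
that contains $(w_0,t_0)$. By (T1), $G$ is a run of graphs and bands. Each of
them meets the preimage of the thin chords over $w_0$, and is therefore
contained in that preimage. Hence \emph{all} the chords that make up $\Psi(G)$
are thin.

Take a translate of $B$ that contains $x_0$ and is contained in $K$, and shrink
it towards $x_0$ by the factor $\lambda=\gamma t_0/(8d^2R)\le1$. We obtain a
convex set $B'\subseteq K$ that contains $x_0$, contains a ball of radius
$\lambda$, and has diameter at most $2d\lambda\le\gamma t_0/(4d)$. By
\eqref{eq:slope}, $B'\subseteq\Psi(\beta\times[t_0/2,2t_0])$. Since $B'$ is
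connected, $B'\subseteq\Psi(G)$.

Consider the line through the origin and the center of that ball. Its slope
$w_1$ lies in $\beta$, so $\|(w_1,1)\|\le\sqrt d+1\le2d$. The chord $I$ of $K$
on this line that contains the center thus satisfies
\[
|I|\ge\frac{2\lambda}{2d}=2ct_0\ge c\inf I .
\]
So $I$ is not thin, which is a contradiction.
\end{proof}

\section{The Case of Low-Dimensional Sites}
\label{sec:low}

We prove Theorem~\ref{thm:low}. Here $p=0$ and $D=d$. Choose one witness for
each trace of $\K$. A witness has positive distance from each of the closed
sets $K_j$ that do not contain it. Hence, if we add to $B$ a sufficiently small
ball and increase all radii slightly, every trace becomes robust. After a
linear transformation, we may thus assume that $B$ is normalized and that all
radii are positive, and we need only count robust traces. By
Proposition~\ref{prop:thick}, it suffices to show that each $K=C\oplus rB$ is
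$c$-thick in $\Omega=\reals^d$, for a constant $c$.

Fix $z$. The slopes of the lines that join $z$ to points of $C$ at other
heights form a set of constant complexity and of dimension at most $d-2$ in
$\reals^{d-1}$. This set lies in some $Z(Q)$, with $Q$ nonzero and of bounded
degree. Let $R\ge4d$, and suppose that $w\in W$ and $z+t(w,1)\in K$ for some
$|t|>Rr$. Since $B$ contains the origin and has diameter at most $2d$, this
point is within distance $2dr\le|t|/2$ of $C$. By \eqref{eq:slope}, $w$ is
within distance $4d^{3/2}/R$ of $Z(Q)$. By (T3), such slopes have measure
$O(1/R)$.

Fix $R$ so that this measure is at most $1/(8d)$. For every other slope in $W$,
all chords of $K$ on $\ell(z,w)$ lie within distance $Rr$ of $z$.
Lemma~\ref{lem:near}, with $\eta=1/(8d)$, now provides a constant $c$ for which
the bad slopes have total measure at most $1/(4d)$. \hfill$\Box$

\section{The Case of Equal Radii}
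\label{sec:equal}

We prove the following stronger form of Theorem~\ref{thm:equal}. A set is
\emph{locally closed} if it is the intersection of a closed set and an open
set. Allowing such sites covers polyhedral environments whose faces touch each
other: take the relatively open faces as the sites.

\begin{theorem}\label{thm:traces}
Let $C_1,\ldots,C_n\subseteq\reals^D$ be pairwise-disjoint locally closed sets
of constant complexity, and let $B$ be as in Theorem~\ref{thm:equal}. Then the
family of the sets $K_i=C_i\oplus B$ has $O(n^{D-1+\eps})$ traces.
\end{theorem}

For $z=(y,x)$, define the \emph{placement} $B(z)=\{y\}\times(x-B_y)$. It is
connected, and $z\in K_i$ if and only if $B(z)$ meets $C_i$.

\paragraph{Making the traces robust.}
Choose a witness $z_T$ for each trace $T$, and a point of $B(z_T)$ in each of
the $D$ sites of $T$. Replace each $C_i$ by the set of its points that have
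norm at most $1/\delta_0$ and distance at least $\delta_0$ from
$\overline{C_i}\setminus C_i$. This set is compact and of constant complexity.
For small $\delta_0$ it contains all the points chosen in $C_i$, so all traces
survive.

Next, for $\delta>0$, let $C_i^\delta$ be the open $\delta$-neighborhood of
$C_i$ in $\reals^D$. Let $B^\delta_y$ be the Minkowski sum of
$\conv\bigl(\bigcup_{\|y'-y\|\le\delta}B_{y'}\bigr)$ with the closed ball of
radius $\delta$. By Carath\'eodory's theorem, $B^\delta$ has constant
complexity. For small $\delta$ the sets $C_i^\delta$ are pairwise disjoint.

If $z_T\in K_i$, then every point within distance $\delta/2$ of $z_T$ lies in
$C_i^\delta\oplus B^\delta$. If $z_T=(y,x)\notin K_j$, then for small $\delta$
none of these points lies in $C_j^\delta\oplus B^\delta$. Indeed, otherwise we
could let $\delta\to0$ and use the compactness of $C_j$ and $B$ to obtain
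$x\in(C_j)_y\oplus\conv B_y=(K_j)_y$. So for small $\delta$ every trace becomes
robust.

From now on we therefore assume that the sites are open, that each nonempty
fiber of $B$ is a compact convex set with nonempty interior, and that only
robust traces are counted.

\subsection{Placements that meet a hypersurface}

\begin{lemma}\label{lem:wall}
Let $P$ be a nonzero polynomial of degree at most $\Delta$ on $\reals^D$, and
let $\Omega=\{z\mid B(z)\cap Z(P)\ne\emptyset\}$. Then $O(n^{D-1+\eps})$ traces
are robust in $\Omega$, where the constant depends also on $\Delta$.
\end{lemma}

\begin{proof}
Delete from $\Omega$ the fibers on which $P$ vanishes identically; they have
total volume zero. For each $y$ with $B_y\ne\emptyset$, choose an invertible
linear map $L_y$ such that $L_yB_y$ is normalized. For other $y$, let $L_y$ be
the identity. By definable choice~\cite[Chapter~6]{vdD}, we may take
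$y\mapsto L_y$ to be semi-algebraic of constant complexity.

Apply the bijection $(y,x)\mapsto(y,L_yx)$ to $\Omega$ and to all the $K_i$. It
preserves constant complexity and traces and, by Fubini's theorem, it preserves
sets of volume zero. In the new coordinates, each nonempty fiber of $K_i$ is a
union of translates of a normalized set. Each nonempty fiber of $\Omega$ lies
within distance $d$ of the zero set of a nonzero polynomial of degree at most
$\Delta$ on $\reals^d$.

Fix $z=(y,x)\in\Omega$ and $R\ge1$, and let $\mu$ be the measure of the slopes
$w\in W$ with $|J(z,w)|>R$. For each of them, $\Omega_y$ contains $x+t(w,1)$
either for all $t\in[0,R/2]$ or for all $t\in[-R/2,0]$. These segments sweep a
volume of at least $\mu(R/2)^d/d$ inside the ball of radius $R\sqrt d$ about
$x$. By (T3) this volume is $O(R^{d-1})$, so $\mu=O(1/R)$.

Fix $R$ so that $\mu\le1/(8D)$. For every other slope in $W$, any chord
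contained in $J(z,w)$ is within distance $R$ of $z$. Lemma~\ref{lem:near}, with
$r=1$ and $\eta=1/(8D)$, now shows that each $K_i$ is $c$-thick in $\Omega$ for
a constant $c$. The lemma follows from Proposition~\ref{prop:thick}.
\end{proof}

\subsection{The remaining placements}

We return to the original coordinates and regard $\reals^D$ as
$\reals^{D-1}\times\reals$. Let $G(m)$ be the maximum number of robust traces
in a subfamily of at most $m$ members. Consider $m$ sites. For each of them,
let $Q_i$ be the polynomial on $\reals^{D-1}$ that (T1) provides for $C_i$.
Apply (T2) to these polynomials, with a large constant $\Delta$, to obtain $P$.
The \emph{wall} is the hypersurface $Z(P)\times\reals$.

By Lemma~\ref{lem:wall}, all but $O_\Delta(m^{D-1+\eps})$ robust traces have a
witness whose placement avoids the wall. Being connected, this placement lies
in a single prism $\tau\times\reals$, where $\tau$ is a cell.

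A \emph{piece} in this prism is a component of $C_i\cap(\tau\times\reals)$ for
some $i$. It is \emph{short} if $Z(Q_i)$ meets $\tau$, and \emph{long}
otherwise. By (T2), only $O(m/\Delta)$ sites have short pieces in any one
prism. By (T1), a site has at most $q=O(1)$ long pieces in any one prism. Here
and in the next lemma the constants do not depend on $\Delta$.

\begin{lemma}\label{lem:short}
Each site has $O(\Delta^{D-2})$ short pieces in all the prisms together.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the collection of the components of $\tau\setminus Z(Q_i)$,
over all cells $\tau$ that meet $Z(Q_i)$. Since $C_i$ is open, each of its
short pieces is open, and hence meets $\sigma\times\reals$ for some
$\sigma\in\Sigma$. By (T1), $C_i\cap(\sigma\times\reals)$ has $O(1)$
components. So it suffices to prove that $|\Sigma|=O(\Delta^{D-2})$.

Each $\sigma\in\Sigma$ is a proper open subset of a connected cell $\tau$, so
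it has a boundary point in $\tau$, and $Q_i$ vanishes at this point. Thus
$|Q_i|$ takes all sufficiently small positive values on $\sigma$. For a small
enough $\xi>0$, every $\sigma\in\Sigma$ therefore meets $Z(Q_i^2-\xi)$, and so
contains a whole component of $Z(Q_i^2-\xi)\setminus Z(P)$. By (T2) there are
$O(\Delta^{D-2})$ such components.
\end{proof}

Fix a cell $\tau$. In each long piece over $\tau$, choose the graph of a
continuous function on $\tau$. \emph{Since the sites are pairwise disjoint, so
are these graphs.} As $\tau$ is connected, the functions are totally ordered,
say $g_1<\cdots<g_k$, where $k\le qm$. Put $g_0=-\infty$, and $g_j=+\infty$ for
$j>k$. Every short piece avoids all the graphs, so it lies between two
consecutive ones. The long piece that contains the graph of $g_j$ lies strictly
between $g_{j-1}$ and $g_{j+1}$.

For $0\le j\le k$, the \emph{zone} $Y_j$ is the part of the prism strictly
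between $g_j$ and $g_{j+qD+1}$. A zone meets at most $q'=qD+2$ long pieces, and
a short piece meets at most $qD+1$ zones.

Let $z$ be a witness of a trace $T$, with $B(z)\subseteq\tau\times\reals$. The
placement $B(z)$ meets exactly $D$ sites, and hence at most $qD$ graphs. Let
$j$ be the largest index for which $B(z)$ lies strictly above $g_j$. By
connectivity, $B(z)\subseteq Y_j$. So all the sites of $T$ meet $Y_j$, and $T$
is a robust trace of the subfamily defined by the sites that meet $Y_j$.

\paragraph{Putting it all together.}
For a zone $Y$ of any prism, let $s_Y$ be the number of sites that have a short
piece meeting $Y$. There are $O(m\Delta^{D-1})$ zones. By (T2) and
Lemma~\ref{lem:short},
\[
s_Y\le a_3m/\Delta,\qquad\sum_Ys_Y\le a_4m\Delta^{D-2},
\]
where $a_3$ and $a_4$ do not depend on $\Delta$. Put $\alpha=D-1+\eps$. We have
shown that the number of robust traces is at most
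\[
\sum_YG(s_Y+q')+O_\Delta(m^\alpha).
\]
The zones with $s_Y\le q'$ contribute $O(1)$ each, and are absorbed by the last
term. For the other zones, $s_Y+q'\le2s_Y<m$ once $\Delta>2a_3$. Assuming
inductively that $G(s)\le Ms^\alpha$ for $s<m$, they contribute at most
\[
M2^\alpha\Bigl(\frac{a_3m}{\Delta}\Bigr)^{\alpha-1}a_4m\Delta^{D-2}
=2^\alpha a_3^{\alpha-1}a_4\,\Delta^{-\eps}\cdot Mm^\alpha .
\]
Choose $\Delta$ so that this is at most $Mm^\alpha/2$, and then choose $M$ so
that the term $O_\Delta(m^\alpha)$ is at most $Mm^\alpha/2$ too. This completes
the induction, and proves Theorems~\ref{thm:traces} and~\ref{thm:equal}.
\hfill$\Box$

\paragraph{Proof of Corollary~\ref{cor:rigid}.}
Let $A$ be the robot and $O_1,\ldots,O_n$ the obstacles. For translations,
apply Theorem~\ref{thm:equal} with $p=0$ and $B=-A$. For rigid motions, put
$p=d(d-1)/2$. The rotation group is covered by the interiors of $O(1)$ rational
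charts $y\mapsto\rho(y)$, each defined on the closed unit ball of $\reals^p$;
for instance, take translates of the Cayley parametrization. In each chart put
$B_y=-\rho(y)A$ and $C_i=\reals^p\times O_i$. Then $x+\rho(y)A$ meets $O_i$
exactly when $(y,x)\in C_i\oplus B$, and Theorem~\ref{thm:equal} applies with
$D=d(d+1)/2$. \hfill$\Box$

\section{The Case of Random Radii}
\label{sec:random}

\subsection{The upper bound}

Write $\Theta=\{\theta_1\ge\cdots\ge\theta_n\}$, and say that the site that
receives $\theta_j$ has \emph{rank} $j$. The sites, listed by rank, form a
uniformly random permutation. Let $t(m)$ be the maximum number of traces of any
$m$ of the sites when they are all expanded by a common radius. By
Theorem~\ref{thm:traces} with $p=0$, we have $t(m)=O(m^{d-1+\eps})$. We
identify a trace with its set of sites.

Let $T$ be a trace of $\K$, with witness $z$. Let $j$ be the smallest rank in
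$T$, and let $S$ be the set of sites of rank less than $j$. Since $B$ is convex
and contains the origin, $rB$ grows with $r$. The sites of $T$ have radii at
most $\theta_j$, and those of $S$ have radii at least $\theta_j$. Therefore
\[
z\in C\oplus\theta_jB\quad\text{for }C\in T,\qquad
z\notin C\oplus\theta_jB\quad\text{for }C\in S.
\]
In other words, $T$ is a trace of $S\cup T$ for the \emph{common} radius
$\theta_j$.

Now fix $d$ ranks $j=j_1<j_2<\cdots<j_d$. Let $T$ be the set of sites with
these ranks, and let $S$ be as above. Conditioned on the set $S\cup T$, which
has $j+d-1$ elements, $T$ is a uniformly random $d$-element subset of it. The
radius $\theta_j$ is not random. So $T$ is a trace of $\K$ with probability at
most $t(j+d-1)/\binom{j+d-1}{d}$. Summing over all choices of the ranks, the
expected number of traces of $\K$ is at most
\begin{equation}\label{eq:sum}
\sum_{j=1}^{n-d+1}\binom{n-j}{d-1}\frac{t(j+d-1)}{\binom{j+d-1}{d}}
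=O\Bigl(n^{d-1}\sum_{j=1}^nj^{-1+\eps}\Bigr)=O(n^{d-1+\eps}).
\end{equation}
This proves the upper bound in Theorem~\ref{thm:random}. \hfill$\Box$

\paragraph{Proof of Corollary~\ref{cor:level}.}
Keep each site, together with its radius, independently with probability
$1/(k+1)$. A $d$-tuple that defines a vertex of depth at most $k$ becomes a
trace of the sample with probability at least
$(k+1)^{-d}\bigl(1-\frac1{k+1}\bigr)^k\ge e^{-1}(k+1)^{-d}$. Conditioned on the
sampled sites and on the multi-set of their radii, the sample obeys the
permutation model. Its size $m$ is binomial, with mean $n/(k+1)\ge1/2$. By
\eqref{eq:sum}, its expected number of traces is
$O(\EE[m^{d-1+\eps}])=O((n/k)^{d-1+\eps})$. Each tuple defines $O(1)$ vertices,
so the expected number of vertices of depth at most $k$ is
$O(k^d(n/k)^{d-1+\eps})$. \hfill$\Box$

\subsection{The lower bound}

Suppose that the origin is interior to $B$ and that $\theta_n>0$. Let $H>0$ be
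the maximum height of a point of $B$, and put $m=\lfloor(n-1)/(d-1)\rfloor$.
Choose distinct numbers $h_1,\ldots,h_{d-1}\in(0,\theta_nH)$ and a very large
number $L$. The sites are
\[
C_0=\{x_d\le0\},\qquad
C_{ij}=\{x_i=jL,\ x_d=h_i\}\quad(1\le i<d,\ 1\le j\le m),
\]
together with points far above them, to bring the total to $n$. These sites are
convex and pairwise disjoint. For each $i$, the expansions of
$C_{i1},\ldots,C_{im}$ are pairwise disjoint too, because $L$ is large.

If $C_0$ receives the radius $r_0$, its expansion is bounded by the hyperplane
$\Pi=\{x_d=r_0H\}$. If $C_{ij}$ receives a radius $r\ge r_0$, then
$h_i<r_0H<h_i+rH$. So $\Pi$ crosses the interior of the expansion of $C_{ij}$,
and cuts it in a slab orthogonal to the $x_i$-axis.

Choose one site $C_{ij}$ for each $i$. With probability at least $1/d$, none of
them has a smaller radius than $C_0$. In that case the $d-1$ slabs meet in a
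box in $\Pi$, whose $2^{d-1}$ corners are vertices of $\U$. The expected
complexity is thus at least $m^{d-1}/d=\Omega(n^{d-1})$. This completes the
proof of Theorem~\ref{thm:random}. \hfill$\Box$

\medskip
A variant shows that the radii cannot be left to an adversary. Take
$m=\lfloor n/d\rfloor$ and $h_i<H/2$, and give every $C_{ij}$ the radius $1$.
Replace $C_0$ by $m$ horizontal hyperplanes at distinct heights in $(H/2,H)$,
all with a tiny radius. Each of them contributes at least $m^{d-1}$ vertices,
for a total of $\Omega(n^d)$. In particular, the bound $d-2$ on the dimension
in Theorem~\ref{thm:low} cannot be raised.

\section{Discussion}

We have determined the exponent of the expected complexity of a union of
randomly expanded disjoint sets, in every dimension and for every convex $B$ of
constant complexity. The main step is deterministic: the whole free space of a
convex robot obeys the bound that was known for a single component.

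Several questions remain open.
(i) Can the factor $n^\eps$ be replaced by a polylogarithmic one? Our constants
come from Ramsey's theorem and are very large, and in low dimensions the
special-purpose bounds of~\cite{AHKS,ArS,HR,KLPS,LS} are sharper where they
apply. The reduction \eqref{eq:sum} itself loses at most a logarithmic factor,
so the question is about equal radii.
(ii) Is the exponent $5$ in Corollary~\ref{cor:rigid} attained by some convex
body in $\reals^3$? Our lower bound covers only translations.
(iii) Can the shallow part of the arrangement be constructed in time close to
the bound of Corollary~\ref{cor:level}? This would be the main step towards
extending the network vulnerability algorithm of~\cite{AHKS} to higher
dimensions.

Finally, $\bd\U$ is a level set of a Voronoi diagram of the sites, under a
convex distance function and with multiplicative weights. Our theorems bound
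each level set by $O(n^{d-1+\eps})$, for equal or random weights. They do not
give this bound for the whole diagram, for which Theorem~\ref{thm:equal}, with
the scale of $B$ as a parameter, yields only the exponent $d$ of a general
lower envelope.

\end{document}
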